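\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{Ginzburg-Landau dynamics of the order parameter\\ near the critical temperature of BCS theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
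\maketitle

\begin{abstract}
We derive a dissipative time-dependent Ginzburg-Landau equation from the Hamiltonian dynamics of BCS theory near the critical temperature. Its friction coefficient is an operator, determined by the Andreev scattering matrices of the order parameter. The result holds in three dimensions, for the BCS-Gor'kov interaction at any coupling, and for slowly prepared, spatially localized order parameters of any amplitude.
\end{abstract}

\section{Introduction and main result}

We study fermions with an attractive interaction at temperatures near the critical temperature $T_c$ of BCS theory \cite{BCS}. In equilibrium, the macroscopic profile of the pair density is then governed by the Ginzburg-Landau (GL) functional. This was found by Gor'kov \cite{Go} and proved in \cite{FHSS}; see \cite{DHM} for magnetic fields and \cite{FHO} for general critical points. Out of equilibrium the profile is expected to relax, and a time-dependent GL equation was proposed for it in \cite{Sc,AT,SRE}. Hainzl and Schlein \cite{HS} derived the macroscopic dynamics of BCS theory at low density and zero temperature, where it is given by the Gross-Pitaevskii equation. They posed the problem of deriving a time-dependent equation of GL type near $T_c$. Here we give such a derivation, for the BCS-Gor'kov interaction and for order parameters decaying at infinity.

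\medskip

The rigorous evidence so far has been negative. Gor'kov and Eliashberg \cite{GE} had argued that the proposed equation requires a gapless regime. Frank, Hainzl, Schlein and Seiringer \cite{FHSchS} considered translation-invariant states with $|T-T_c|\le h^2$ and with free energy density at most $Ch^4$ above the normal state. They proved that the squared modulus of the rescaled order parameter changes by at most $Ch^{1/2}$, for all times. They concluded that the time-dependent GL equation cannot be obtained from the time-dependent BCS, or Bogoliubov-de Gennes (BdG), equation, and asked which additional effect could produce it.

\medskip

For a localized order parameter, the escape of quasi-particles is such an effect, and it is already contained in the BdG equation. If $|T-T_c|\simeq h^2$, the gap has size $h$, varies over distances $h^{-1}$, and evolves over times $h^{-2}$. Quasi-particles cross the superconducting region in the much shorter time $h^{-1}$. They carry free energy away and are replaced by thermal ones, so the surrounding normal gas acts as a heat bath. However, the product of the gap and the crossing time is of order one. The quasi-particles therefore undergo Andreev reflection \cite{An} with probability of order one, and the friction depends on the order parameter already at leading order. The limiting equation has the usual GL force, but a different friction term from the one in \cite{Sc,AT,SRE}.

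\medskip

A BCS state is an operator $0\le\Gamma\le1$ on $L^2(\bR^3)\oplus L^2(\bR^3)$ of the form
\[ \Gamma=\begin{pmatrix}\gamma&\alpha\\ \overline\alpha&1-\overline\gamma\end{pmatrix}. \]
We set $p=-i\nabla$, $\eps=p^2-\mu$, $\sigma=\mathrm{diag}(1,-1)$ and $H_0=\sigma\eps$. With $f_T(E)=(1+e^{E/T})^{-1}$, the normal state is $\Gamma_n=f_T(H_0)$. As in \cite{BCS,Go}, the particles feel a contact attraction of strength $g$, restricted to an energy shell around the Fermi surface by a Debye cutoff $\ph=\ph(\eps)$.

\bigskip
\noindent{\bf Condition 1.} We have $\mu>0$ and $g>0$. The function $\ph\in C_c^\infty(\bR)$ is real, $\ph(0)=1$, and $\{\ph\ne0\}$ is an interval $(e_-,e_+)$ with $e_->-\mu$.
\bigskip

\noindent For a function $u$ on $\bR^3$ and a block operator $A$, let
\[ u^\sharp=\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix},\qquad \wh u=\ph\,u^\sharp\ph,\qquad \varrho[A](x)=(\ph A_{12}\ph)(x,x). \]
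We write $\|\cdot\|_2$ for both the $L^2$ and the Hilbert-Schmidt norm. Then $\|\wh u\|_2\le C\|u\|_2$, $\|\varrho[A]\|_2\le C\|A\|_2$ and $\|\varrho[A]\|_\infty\le C\|A\|$. With time measured in units of $h^{-2}$, the BdG equation reads
\begin{equation}\label{eq:BdG}
ih^2\partial_t\Gamma_t=[H_0+\wh\Delta_t,\Gamma_t],\qquad \Delta_t(x)=-g\,\varrho[\Gamma_t](x)+gh^3j(t,hx).
\end{equation}
Our main interest is the autonomous case $j=0$. The weak external pair field $j$ serves to prepare states. Equation (\ref{eq:BdG}) is globally well posed for $\|\Gamma_0-\Gamma_n\|_2<\infty$, by a fixed point argument and the conservation of $\|\Gamma_t\|$. The rescaled order parameter is
\[ \psi^h_t(X)=h^{-1}\Delta_t(X/h). \]

Let $\nu(\eps)=\sqrt{\eps+\mu}/(4\pi^2)$ be the density of states and $v_F=2\sqrt\mu$ the Fermi velocity. We define
\[ m_T(E,E')=-\frac{f_T(E)-f_T(E')}{E-E'},\qquad \chi_T(P)=\int\frac{dk}{(2\pi)^3}\,\ph_+^2\ph_-^2\,m_T(\eps_+,-\eps_-), \]
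where $\pm$ indicates evaluation at the momenta $k\pm P/2$. The critical temperature is the unique solution $T_c>0$ of $g\chi_{T_c}(0)=1$. We fix $D\in\bR$ and set
\[ T=T_c(1-Dh^2),\qquad m(\eps)=m_{T_c}(\eps,-\eps)=\frac{\tanh(\eps/2T_c)}{2\eps}. \]
The log-convexity of $\sinh x/x$ gives $m_{T_c}(\eps,-\eps')^2\le m(\eps)m(\eps')$. Hence
\begin{equation}\label{eq:static}
\frac1g-\chi_{T_c}(P)\ge\frac12\int\frac{dk}{(2\pi)^3}\big(\ph_+^2m_+^{1/2}-\ph_-^2m_-^{1/2}\big)^2\ge c\min(P^2,1).
\end{equation}
In particular $\chi_{T_c}(P)=g^{-1}-\lambda_0P^2+O(P^4)$ with $\lambda_0>0$. The other coefficients are
\begin{gather*}
\lambda_1=\int\frac{\nu\ph^4\,d\eps}{4T_c\cosh^2(\eps/2T_c)}>0,\qquad \lambda_2=-\int\nu\ph^8\,\frac{m'}{2\eps}\,d\eps>0,\\
\gamma_1=\frac{\pi\nu(0)}{8T_c}>0,\qquad \gamma_2=\mathrm{p.v.}\int\nu\ph^4\,\frac{m}{2\eps}\,d\eps .
\end{gather*}

It remains to define the friction. Let $\psi$ belong to the Schwartz space $\cS=\cS(\bR^3)$. On the line $X=y+v_Fs\omega$, with $\omega\in S^2$ and $y\perp\omega$, consider the Andreev operator
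\begin{equation}\label{eq:andreev}
L^0=-i\sigma\partial_s+\psi^\sharp(y+v_Fs\omega)\qquad\text{on }L^2(\bR;{\mathbb C}^2).
\end{equation}
For $E\in\bR$, every solution of $L^0\Psi=E\Psi$ behaves like $e^{i\sigma Es}c^\pm$ as $s\to\pm\infty$. The scattering matrix $S=S_\psi(\omega,y,E)\in U(2)$ maps $(c_1^-,c_2^+)$ to $(c_1^+,c_2^-)$. Let $\delta_uS$ be the real derivative of $S_\psi$ in the direction $u$. We define a real-linear operator $K_\psi$ on $L^2(\bR^3)$ by
\begin{equation}\label{eq:K}
\re\int\bar u\,K_\psi u'\,dX=\frac{v_F}{2\pi}\int_{S^2}d\omega\int_{\omega^\perp}dy\int_\bR dE\;\tr\,(\delta_uS)^*\,\delta_{u'}S ,
\end{equation}
where $d\omega$ has total mass one. The limiting equation is
\begin{equation}\label{eq:GL}
\Phi_0[\psi]:=(\gamma_1K_\psi-i\gamma_2)\,\partial_t\psi-\lambda_0\nabla^2\psi-\lambda_1D\psi+\lambda_2|\psi|^2\psi=j .
\end{equation}
For $j=0$ it has a smooth local solution for every initial value in $\cS$, by Proposition \ref{prop:GL} below.

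\begin{theorem}\label{thm:main}
Assume Condition 1, and let $\psi\in C^\infty([0,t_*];\cS)$ solve (\ref{eq:GL}) with $j=0$. For all small $h$ there is a BCS state $\Gamma^h_0$ with the following property. If $\Gamma_t$ solves (\ref{eq:BdG}) with $j=0$ and $\|\Gamma_0-\Gamma_0^h\|_2\le h^5$, then
\begin{equation}\label{eq:conv}
\|\psi^h_t-\psi_t\|_{H^2}\le Ch^{1/15},\qquad \|\Gamma_t-f_T(H_0+\wh\Delta_t)\|\le Ch^2
\end{equation}
for all $t\in[0,t_*]$, with $C$ independent of $h$.
\end{theorem}

The state $\Gamma_0^h$ is obtained from the normal state by switching a pair field on and off. This process is itself governed by (\ref{eq:GL}). Let $\cX$ be the Fr\'echet space of all $\psi\in C^\infty((-\infty,t_*];\cS)$ vanishing for $t\le0$.

\begin{theorem}\label{thm:source}
Assume Condition 1, and let $\psi,j\in\cX$ satisfy (\ref{eq:GL}). Then, for small $h$, the solution of (\ref{eq:BdG}) with $\Gamma_0=\Gamma_n$ satisfies (\ref{eq:conv}) on $[0,t_*]$.
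\end{theorem}

{\bf Remarks:}
\begin{itemize}
\item Neither $g$ nor $\psi$ has to be small. Both signs of $T-T_c$ are allowed, and $t_*$ is any time up to which the GL solution stays smooth.
\item The limit is irreversible, although (\ref{eq:BdG}) is Hamiltonian. For $j=0$,
\[ \frac d{dt}\int\Big(\lambda_0|\nabla\psi|^2-\lambda_1D|\psi|^2+\frac{\lambda_2}2|\psi|^4\Big)=-2\gamma_1\re\int\overline{\partial_t\psi}\,K_\psi\partial_t\psi\le-c\|\partial_t\psi\|_2^2 . \]
For $T>T_c$, small solutions of (\ref{eq:GL}) are global and decay exponentially. The BCS order parameter then decreases by any prescribed factor, once $h$ is small enough. By \cite{FHSchS}, such decay is not to be expected for translation-invariant states.
\item We have $K_0=1$, and $K_\psi$ is smooth and even in $\psi$. The classical friction $\gamma_1$ is thus correct up to terms quadratic in the amplitude. But $K_\psi\neq1$ for every $\psi\ne0$. Indeed, if $R(E)$ is the reflection coefficient of (\ref{eq:andreev}), then $\tr|\delta_{i\psi}S|^2=2|R|^2$. The trace formula $\pi\int|\psi|^2ds=-\int\ln(1-|R|^2)dE$ (see \cite[Ch.~I]{FT}) therefore gives $\re\int\overline{i\psi}\,K_\psi(i\psi)<\|\psi\|_2^2$. Since $\partial_t\psi$ can be prescribed freely in Theorem \ref{thm:source}, that theorem becomes false if $K_\psi$ is replaced by $1$.
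\item Expressions of the form $\tr\,\delta S^*\delta S$ are known to describe dissipation in quantum pumps \cite{AEGS}, ferromagnets \cite{BTB} and nanomechanical systems \cite{BKEO}. We are not aware of an earlier appearance of (\ref{eq:K}), (\ref{eq:GL}).
\item We do not treat the local potentials $V(x-y)$ of \cite{HS,FHSchS}, or magnetic fields. Nor do we treat general initial states of small free energy, for which an initial layer is expected. We have not tried to optimize the exponents $1/15$ and $5$.
\end{itemize}

The proof combines an approximate solution of arbitrarily high order with a linear stability estimate, a scheme familiar from other singular limits (see, e.g., \cite{ABC}). The main difficulty is stability over times of order $h^{-2}$, around a background which changes the scattering at order one. We use the Hessian of the relative entropy (cf.\ \cite{FHSS}), Kato smoothing \cite{Ka}, and an interaction Morawetz estimate in the spirit of \cite{CKSTT}, with a multiplier adapted to Andreev reflection.

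We first collect the properties of the limiting equation. Below, $\jb x=(1+|x|^2)^{1/2}$, and $A\lesssim B$ means $A\le CB$ with $C$ independent of $h$. We put $\|\psi\|_*=\sup\jb X^4|\psi(X)|$. We denote by $\Sigma^N$ the space of all $u$ with $Z^\beta u\in L^2$ for every product $Z^\beta$ of at most $N$ of the operators $\partial_k$, $iX_k$. Note that $\|u\|_*\lesssim\|u\|_{\Sigma^6}$.

\begin{proposition}\label{prop:GL}
(a) $K_\psi$ is bounded and symmetric on the real Hilbert space $L^2(\bR^3)$. It satisfies $K_\psi\ge c>0$, uniformly for bounded $\|\psi\|_*$, and $K_0=1$.

(b) For $\psi_0\in\cS$ and $j=0$, (\ref{eq:GL}) has a unique solution in $C^\infty([0,t_*];\cS)$ for some $t_*>0$. If $D<0$ and $\psi_0$ is small in $\Sigma^{14}$, the solution is global and decays exponentially in $\Sigma^{12}$.

(c) The map $\Phi_0:\cX\to\cX$ is smooth, with derivatives bounded on bounded sets, and $\Phi_0'[\psi]$ is an isomorphism of $\cX$ for every $\psi\in\cX$.
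\end{proposition}

\begin{proof}
We start on a fixed line, where we use the standard scattering theory of (\ref{eq:andreev}); see \cite[Ch.~I]{FT}. If $L^0\Psi=E\Psi$, then $\Theta=e^{-i\sigma Es}\Psi$ solves $\Theta'=(-ie^{-2iEs}\psi)^\sharp\,\Theta$. The transfer matrix of this system and the scattering matrix are
\[ \begin{pmatrix}\bar a&b\\ \bar b&a\end{pmatrix},\qquad S=\frac1a\begin{pmatrix}1&b\\-\bar b&1\end{pmatrix},\qquad\text{where }|a|^2-|b|^2=1 . \]
The $n$-th term of the Picard series for $a$ or $b$ is the Fourier transform, at $2E$, of an ordered $n$-fold convolution with $L^1$ norm at most $\|\psi\|_1^n/n!$. Placing one factor in $\jb s^{-1}L^2$ shows that $a-1\in H^1(\bR)$. Since $|a|\ge1$, also $1/a-1\in H^1$, so $1/a$ is the Fourier transform of a finite measure. It follows that $\delta_{u_1}\cdots\delta_{u_k}S$ is the Fourier transform of a function bounded by
\[ \sum_\pm\rho*|u_1(\pm\,\cdot)|*\dots*|u_k(\pm\,\cdot)|, \]
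with a measure $\rho$ whose mass is controlled by $k$ and $\|\psi\|_*$. The right side of (\ref{eq:K}), and each of its derivatives in $\psi$, is a multilinear form in functions $u_1,\dots,u_n$. By Plancherel's theorem, Young's inequality and integration over the lines, it is bounded by
\begin{equation}\label{eq:multi}
C_n(\|\psi\|_*)\,\|u_k\|_2\,\|u_l\|_2\prod_{i\ne k,l}\|u_i\|_*\qquad\text{for any }k\ne l .
\end{equation}
In particular $K_\psi$ is bounded. The first Picard term gives $K_0=1$.

For the lower bound, let $\Psi(s,E)$ be the matrix solution whose incoming amplitudes form the identity matrix. It is bounded, and $(2\pi)^{-1/2}\Psi$ is the kernel of a unitary diagonalizing $L^0$. For $u\in\cS(\bR)$ set
\[ Q_u(E,E')=\int\Psi(s,E)^*u^\sharp\Psi(s,E')\,ds,\qquad Q_u(E)=Q_u(E,E). \]
Integrating the derivatives of $\Psi^*\sigma\delta_u\Psi$ and of $\Psi(\cdot,E)^*u^\sharp\sigma\Psi(\cdot,E')$ gives, respectively,
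\begin{equation}\label{eq:Q}
S^*\delta_uS=-iQ_u(E),\qquad |Q_u(E,E')|\le C_u\jb{E+E'}^{-1}.
\end{equation}
Let $Y(\tau)=\int_0^\tau e^{-i\tau'L^0}u^\sharp e^{i\tau'L^0}d\tau'$. In the spectral representation, $\tau^{-1}\|Y(\tau)\|_2^2$ is an integral of $\tr|Q_u(E,E')|^2$ against a Fej\'er kernel in $E-E'$. Hence
\begin{equation}\label{eq:fejer}
\lim_{\tau\to\infty}\tau^{-1}\|Y(\tau)\|_2^2=\frac1{2\pi}\int\tr|\delta_uS|^2\,dE .
\end{equation}
Let $Y^0$ be the same operator for $\psi=0$. Its $12$-entry has the kernel $\frac12u(\frac{s+s'}2)1_{\{0<s-s'<2\tau\}}$, so $\|Y^0(\tau)\|_2^2=\tau\|u\|_2^2$.

Now replace $u^\sharp$ by the operator $J_n$ with kernel $u^\sharp(\frac{s+s'}2)\,nk(n(s-s'))$, where $k\in C_c^\infty$ is real and even, with integral one. Then $Y_n^0\to Y^0$ in Hilbert-Schmidt norm, and so $Y_n\to Y$ by Duhamel's formula. Moreover $\|[s,J_n]\|_2\to0$. We apply Lemma \ref{lm:free} to $Y-Y^0$, and Lemma \ref{lm:mor} with $h=0$, $F=1$ to $Y_n$. This gives
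\[ \|Y(\tau)-Y^0(\tau)\|_2\lesssim\|\jb s^{-1}Y\|_{L^2(0,\tau)}\lesssim\sup_{[0,\tau]}\|Y\|_2 , \]
uniformly in $\tau$ and $u$. Thus (\ref{eq:fejer}) is at least $c\|u\|_2^2$, and integration over the lines proves (a).

The form (\ref{eq:K}) is unchanged if $\psi,u,u'$ are all translated, or all multiplied by $e^{i\kappa\cdot X}$. Indeed, this only shifts $y$ and $E$ and multiplies $S$ by unitaries independent of $\psi$. For $Z=\partial_k$ or $iX_k$ we obtain
\begin{equation}\label{eq:leib} [Z,K_\psi]=\delta_{Z\psi}K_\psi . \end{equation}
When $N\ge12$ operators $Z$ are distributed by this rule, at most one function receives more than $N/2$ of them. By (\ref{eq:multi}), $\psi\mapsto K_\psi$ is therefore smooth from $\Sigma^N$ to the bounded operators on $\Sigma^N$. This gives the first part of (c).

Along a smooth path $\psi$ in $\cS$, the linearization has the form ${\mathcal L}w=B_t\partial_tw-\lambda_0\nabla^2w+V_tw$, with $B_t=\gamma_1K_{\psi_t}-i\gamma_2$. By (\ref{eq:multi}) and (\ref{eq:leib}), $B_t$, $V_t$, their time derivatives and their iterated commutators with the $Z$ are bounded on $L^2$. By (a), $B_t$ is invertible on $L^2$, and hence on every $\Sigma^N$. Let ${\mathbb E}^N$ be the space of $w$ with $w,\partial_tw,\nabla^2w\in L^2((0,t_*);\Sigma^N)$. Testing with $\partial_tw$, and using (a) and Gronwall's lemma, we get
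\[ \|w\|_{{\mathbb E}^N}\lesssim\|{\mathcal L}w\|_{L^2\Sigma^N}\qquad\text{if }w(0)=0, \]
for $N=0$. Commuting with $Z^\beta$ gives the same for all $N$, by induction. The estimate holds uniformly on the segment from $\mathcal L$ to the heat operator, so $\mathcal L$ is onto by the method of continuity. Smoothness in $t$ follows from the equation. This proves (c).

For (b), write $\psi=\psi_0+w$ and keep only $(\gamma_1K_{\psi_0}-i\gamma_2)\partial_tw-\lambda_0\nabla^2w$ on the left side. Since $\sup_t\|w\|_{\Sigma^{12}}\le t_*^{1/2}\|w\|_{{\mathbb E}^{12}}$, we obtain a contraction on the unit ball of ${\mathbb E}^{12}\cap\{w(0)=0\}$ for small $t_*$. For regularity we use the parameter trick of \cite{Ang}. The function $e^{i\kappa\cdot X}\psi(t,X+y)$ solves the same problem with $\nabla$ replaced by $\nabla-i\kappa$, and its initial value is smooth in $(\kappa,y)$. By the implicit function theorem it is smooth in $(\kappa,y)$ near $0$, with values in ${\mathbb E}^{12}$. Hence $\psi\in{\mathbb E}^N$ for all $N$. If $D<0$, the linear estimate holds for $(\gamma_1-i\gamma_2)\partial_t-\lambda_0\nabla^2-\lambda_1D$ on $(0,\infty)$, with a weight $e^{ct}$. The same argument, in a small ball around $0$, then gives the global solution.
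\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:source}}

For an arbitrary $\psi\in\cX$ we set
\[ q(t)=\ph\,\psi^\sharp(t,hx)\,\ph,\qquad H(t)=H_0+hq(t), \]
and we let $\Gamma^\psi$ solve the linear equation $ih^2\partial_t\Gamma^\psi=[H,\Gamma^\psi]$ with $\Gamma^\psi_0=\Gamma_n$. Define
\[ \Phi_h[\psi](t,X)=h^{-3}\Big(g^{-1}h\psi(t,X)+\varrho[\Gamma^\psi_t](X/h)\Big). \]
If $\Phi_h[\psi]=j$, then $\Gamma^\psi$ solves (\ref{eq:BdG}). The next two propositions are proved in Sections \ref{sec:err} and \ref{sec:lin}. In both, the constants are uniform for $\psi$ and $w$ in bounded subsets of $\cX$, so these functions may depend on $h$.

\begin{proposition}\label{prop:cons}
We have $\Phi_h[\psi]-\Phi_0[\psi]=O(h^{1/15})$ and $(\Phi_h'[\psi]-\Phi_0'[\psi])w=O(h^{1/15})$ in every seminorm of $\cX$.
\end{proposition}

\begin{proposition}\label{prop:stab}
For small $h$, every self-adjoint Hilbert-Schmidt solution of
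\begin{equation}\label{eq:lin}
ih^2\partial_t\Xi=[H,\Xi]+[\wh u,\Gamma^\psi],\qquad u=-g\varrho[\Xi],
\end{equation}
satisfies $\|\Xi_t\|_2\lesssim h^{-1}\|\Xi_{t_0}\|_2$ for $0\le t_0\le t\le t_*$.
\end{proposition}

Let $\psi,j$ be as in Theorem \ref{thm:source}. Using Proposition \ref{prop:GL}(c), we define $\psi^{(0)}=\psi$ and
\[ \psi^{(n+1)}=\psi^{(n)}+w_n,\qquad w_n=\Phi_0'[\psi]^{-1}\big(j-\Phi_h[\psi^{(n)}]\big). \]
Then
\[ \Phi_h[\psi^{(n+1)}]-j=\int_0^1\big(\Phi_h'[\psi^{(n)}+\lambda w_n]-\Phi_0'[\psi]\big)w_n\,d\lambda . \]
By Proposition \ref{prop:cons} and induction, $\Phi_h[\psi^{(n)}]-j$ and $w_n$ are $O(h^{(n+1)/15})$ in $\cX$. For a fixed large $n$, the function $\psi^a=\psi^{(n)}$ thus satisfies
\begin{equation}\label{eq:app} \psi^a-\psi=O(h^{1/15}),\qquad \Phi_h[\psi^a]-j=O(h^7)\qquad\text{in }\cX. \end{equation}

Let $\Gamma$ solve (\ref{eq:BdG}) on $[t_0,t_*]$, and suppose that $\Xi=\Gamma-\Gamma^{\psi^a}$ satisfies $\|\Xi_{t_0}\|_2\le2h^5$. We have
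\[ \Delta_t=h\psi^a(t,h\,\cdot)+u+e,\qquad u=-g\varrho[\Xi],\qquad e=gh^3(j-\Phi_h[\psi^a])(t,h\,\cdot). \]
Hence $\Xi$ solves (\ref{eq:lin}), for the background $\psi^a$, with the additional terms $[\wh u,\Xi]+[\wh e,\Gamma]$ on the right. Duhamel's formula and Proposition \ref{prop:stab} give
\[ \|\Xi_t\|_2\lesssim h^4+h^{-3}\sup_{[t_0,t]}\big(\|\Xi\|_2^2+h^7\big). \]
By continuity, $\|\Xi_t\|_2\lesssim h^4$ on $[t_0,t_*]$. The Fourier transform of $u$ is supported in a fixed ball, so $\|h^{-1}u(\cdot/h)\|_{H^2}\lesssim h^{-3/2}\|u\|_2\lesssim h^{5/2}$. With (\ref{eq:app}), this proves the first bound in (\ref{eq:conv}). The second follows because $\Gamma^{\psi^a}=f_T(H)+O(h^2)$ in operator norm, by (\ref{eq:Htilde}) and Lemma \ref{lm:r} below. The choice $t_0=0$, $\Xi_0=0$ gives Theorem \ref{thm:source}. In this case the term $h^4$ is absent and $\|e\|_2\lesssim h^{17/2}$, so the same argument yields $\|\Xi_t\|_2\le h^5$.

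For Theorem \ref{thm:main}, extend $\psi$ smoothly to negative times, with $\psi=0$ for $t\le-1$. Put $j=\Phi_0[\psi]$, which vanishes for $t\ge0$. Let $\Gamma_0^h$ be the value at $t=0$ of the solution of (\ref{eq:BdG}) starting from $\Gamma_n$ at $t=-1$. After a shift of time, the above applies and gives $\|\Gamma_0^h-\Gamma_0^{\psi^a}\|_2\le h^5$. Every $\Gamma_0$ with $\|\Gamma_0-\Gamma_0^h\|_2\le h^5$ thus satisfies the hypothesis on $\Xi$ at time $0$. This proves Theorem \ref{thm:main}. \qed

\section{Control of error terms}\label{sec:err}

Here we prove Proposition \ref{prop:cons}. All operators $\wh u$ act within the shell $e_-\le\eps\le e_+$, on which $p$ and $H$ are bounded. We restrict to the shell whenever this is convenient.

We use the time $\tau=t/h$ and the energy variable $\xi=\eps/h$. With $k=\sqrt{\mu+h\xi}$ and $\wt f$ the Fourier transform, the map $f\mapsto(2\pi kh)^{1/2}\wt f(k\omega)$ embeds $L^2(\bR^3)$ isometrically in $L^2(\bR\times S^2,d\xi\,d\omega)$. We extend $q$ by zero to this space and put $s=i\partial_\xi$, so that $\xi=-i\partial_s$. Then
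\[ L:=H/h=\sigma\xi+q \]
is a one-dimensional Dirac operator. We denote its propagator by $U(\tau,\tau')$. Away from $p=0$,
\begin{equation}\label{eq:xs}
hx=2k\omega s+\frac{ih}k\Big(\nabla_\omega-\frac\omega2\Big),\qquad s=\frac p{2p^2}\cdot hx+\frac{ih}{4p^2}.
\end{equation}
With the angular momentum $\Omega=x\times p$, we set
\[ F=(1+h^2\Omega^2)^{-1},\qquad W=\jb s^{-1}F . \]
For $a(p)=\int\check a(y)e^{iy\cdot p}dy\in C_c^\infty$ we will use the identity
\begin{equation}\label{eq:comm}
[a(p),u]\,hx=\int\check a(y)\big(u(x+y)-u(x)\big)\,h(x+y)\,e^{iy\cdot p}\,dy .
\end{equation}

We call an operator {\it localized} if it is a finite sum of products of operators $a(p)b(hx)a'(p)$, where $a,a'\in C_c^\infty(\bR^3\setminus\{0\})$ and $b$ is a matrix of Schwartz functions, all with bounds uniform in $h$. Such an operator stays bounded when multiplied on either side by powers of $\jb{hx}$. By (\ref{eq:xs}), the same holds for products of $s$ and $h\Omega_k$. Its commutators with $\xi$ and with $p_k/h$ are localized. By (\ref{eq:xs}) and (\ref{eq:comm}) we have $\|[s,q]\|\lesssim h$. Since $[\Omega_k,q]$ is localized, also $\|[F,q]\|\lesssim h$. Hence the results of Appendix \ref{sec:app} apply to $L$.

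\begin{lemma}\label{lm:angle}
For $n=0,1$ we have
\begin{equation}\label{eq:angle}
\|u\,\ph F\jb\xi^{-n}\|_2\lesssim h^{n/2}\|\jb{hx}^{-1}u\|_2,\qquad \|F[s,\wh u]\|_2\lesssim h\|u\|_2+\|\nabla u\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
The spherical Bessel functions satisfy $\sum_l(2l+1)j_l(z)^2=1$, and $|j_l(z)|\lesssim1/z$ for $z\ge2l+1$; see \cite[\S13.74]{Wa}. On the shell, therefore,
\[ \|Fe^{-ik\omega\cdot x}\|^2_{L^2(S^2)}=\sum_l\frac{(2l+1)j_l(k|x|)^2}{(1+h^2l(l+1))^2}\lesssim\jb{hx}^{-2}. \]
Since $\int\ph^2\jb{\eps/h}^{-2n}d\eps\lesssim h^n$, the first bound follows. By (\ref{eq:xs}), $[s,\ph u\ph]$ equals $\sum_k\ph[a_k(p),u]hx_k\ph$ with $a_k\in C_c^\infty$, up to an error of Hilbert-Schmidt norm $O(h\|u\|_2)$. The second bound now follows from (\ref{eq:comm}) and the first bound with $n=0$.
\end{proof}

For a family $A(\tau)$ of localized operators, let $\cI[A](\tau)=\int_0^\tau U(\tau,\tau')A(\tau')U(\tau',\tau)\,d\tau'$. The deviation from local equilibrium is described by $r=\cI[\dot q]$, where $\dot q=\partial_tq$. Indeed,
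\begin{equation}\label{eq:Htilde}
\Gamma^\psi=f_T(\wt H),\qquad \wt H:=U(\tau,0)H_0U(0,\tau)=H-h^2r,\qquad h\partial_tr+i[L,r]=\dot q .
\end{equation}

\begin{lemma}\label{lm:r}
Replace $\psi$ by $\psi+\lambda w$ with $\lambda\in[0,1]$, and let $\partial^\beta$ be any product of $\partial_t$, $\partial_\lambda$ and $\ad(p_k/h)$. Then $\|F^{-2}\jb\xi\,\partial^\beta r\|\lesssim1$. Moreover, $\Phi_h[\psi+\lambda w]$ and all its $\lambda$-derivatives are $O(h^{-3})$ in $\cX$.
\end{lemma}

\begin{proof}
Consider the potential $(\psi+\lambda w)(t+h\tau',hx+y)$ for $-t_*/h\le\tau'\le0$, with $(t,\lambda,y)$ as parameters. Let $U(\tau')$ be its propagator from the initial time. Then $r$ and $\Gamma^\psi$ are evaluated at $\tau'=0$, and $\partial^\beta$ is a derivative in the parameters, up to factors of $i$.

For a vector $f$, the function $\partial^\beta Uf$ solves the equation of Lemma \ref{lm:kato}. The source is a sum of terms $(\partial^{\beta'}q)\,\partial^{\beta-\beta'}Uf$ with $\beta'\ne0$, and $\partial^{\beta'}q$ is localized. By induction,
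\begin{equation}\label{eq:dU} \sup\|\partial^\beta Uf\|+\|\jb s^{-1}\partial^\beta Uf\|_{L^2}\lesssim\|f\| . \end{equation}
Suppose that $A$ and its parameter derivatives are localized. The function $z=\cI[A]Uf$ solves $\partial_{\tau'}z+iLz=AUf$, so its derivatives also satisfy (\ref{eq:dU}). Next, $F^{-2}\partial^\beta z$ solves the free equation with source $F^{-2}\partial^\beta(AUf-iqz)$, and Lemma \ref{lm:kato} applies once more. Hence $F^{-2}\partial^\beta\cI[A]$ is bounded.

To gain the factor $\xi$, note that the anticommutator $\{L,\dot q\}=\sigma[\xi,\dot q]+\{q,\dot q\}$ is localized. As in (\ref{eq:Htilde}), we have $L^2-(L-hr)^2=h\,\cI[\{L,\dot q\}]$. Combining this with the equation for $[L,r]$, we obtain
\[ 2\sigma\xi r=\cI[\{L,\dot q\}]+hr^2-i\dot q+ih\partial_tr-2qr . \]
The first claim follows.

For the second claim we also need weights. The Galilei generators $Z_k(\tau')=\sigma hx_k-2\tau'p_k$ commute with $\partial_{\tau'}+i\sigma\xi$. Since $h|\tau'|\le t_*$, their commutators with localized operators are localized. So (\ref{eq:dU}) remains true if $\partial^\beta$ also contains the derivations $U\mapsto Z_k(\tau')U-UZ_k(-t_*/h)$. The iterated commutators of the $Z_k$ with $\Gamma_n$ are bounded functions of $p$. Hence the iterated commutators of $\ph\,\partial^\beta\Gamma^\psi\ph$ with the $\sigma hx_k$ have bounded kernels. On the diagonal of the $12$-entry, each such commutator produces a factor $2hx_k$. Thus $\varrho[\Gamma^\psi](X/h)$ and its $\lambda$-derivatives are bounded in $\cX$.
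\end{proof}

\begin{lemma}\label{lm:point}
We have $|\Phi_h[\psi]-\Phi_0[\psi]|(t,X)\lesssim h^{1/14}\jb X^2$.
\end{lemma}

This implies Proposition \ref{prop:cons}. Indeed, let $E(t,X,\lambda)=(\Phi_h-\Phi_0)[\psi+\lambda w]$. By Lemma \ref{lm:r}, $E$ and all its derivatives are $O(h^{-3}\jb X^{-N})$ for every $N$. With Lemma \ref{lm:point}, we get $E=O(h^\vartheta\jb X^{-N})$ for all $\vartheta<1/14$ and all $N$. We then apply the inequality $\|E\|_{C^k}\lesssim\|E\|_{C^0}^{1-k/n}\|E\|_{C^n}^{k/n}$ on unit cubes, with $n$ large.

\begin{proof}[Proof of Lemma \ref{lm:point}]
{\it Step 1: the static terms.} On the shell we have $f_T(A)=\oint f_T(z)(z-A)^{-1}\frac{dz}{2\pi i}$ for $A=H$ and $A=\wt H$, with a fixed contour. We expand $f_T(H)$ in $hq$. Terms of even order are diagonal and do not contribute to $\varrho$. The remainder of order five is $O(h^5)$. The first order term contributes $-h\chi_T(-ih\nabla)\psi$.

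The kernels of $\ph(z\mp\eps)^{-1}\ph$ decay rapidly. In the third order term we may therefore replace $\psi$ by the constant $\psi(t,X)$, with an error $O(h^4)$. For a constant gap $\Delta$ and $T=T_c$, the value of $\varrho$ is $-\Delta\int\nu\ph^4m\big(\sqrt{\eps^2+\ph^4|\Delta|^2}\big)d\eps$. Altogether,
\[ h^{-3}\big(g^{-1}h\psi+\varrho[f_T(H)]\big)=-\lambda_0\nabla^2\psi-\lambda_1D\psi+\lambda_2|\psi|^2\psi+O(h). \]

For self-adjoint $A$, let
\begin{equation}\label{eq:m} \fm_AB=-\oint f_T(z)(z-A)^{-1}B(z-A)^{-1}\frac{dz}{2\pi i}. \end{equation}
In the spectral representation of $A$, this multiplies the kernel of $B$ by $m_T(E,E')$. We have $f_T(\wt H)-f_T(H)=h^2\fm_Hr+O(h^4)$. By Lemma \ref{lm:r},
\[ \|r(z-H_0)^{-1}\ph\delta_x\|\lesssim\|\jb\xi^{-1}\ph\delta_x\|\lesssim h^{1/2}. \]
The resolvent identity thus gives $\varrho[\fm_Hr]=\varrho[\fm_0r]+O(h^{3/2})$, where $\fm_0$ is $\fm_{H_0}$ at $T=T_c$. With $u=\partial_t\psi(t,\cdot)$, it remains to show that
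\begin{equation}\label{eq:goal}
h^{-1}\varrho[\fm_0r](X/h)=\big((\gamma_1K_\psi-i\gamma_2)u\big)(X)+O(h^{1/14}\jb X^2).
\end{equation}

{\it Step 2: large $\xi$.} We move the origin to the point $X/h$. Let $e_1,e_2$ be the basis of ${\mathbb C}^2$. For functions $\zeta,\zeta'$ of $\xi$ alone, put $I(\zeta\otimes\zeta',A)=\langle\bar\zeta e_1,A\zeta'e_2\rangle$. A partition of unity and Fourier series extend $I(\cdot,A)$ to $w\in C_c^\infty(\bR^2)$. If $\jb\xi\ad(\xi)^kA$ is bounded for $k\le4$, they also give
\begin{equation}\label{eq:I}
|I(w,A)|\lesssim\sum_{n,n'\in{\mathbb Z}}\jb n^{-1}\jb{n-n'}^{-4}\,\|w\|_{C^2((n,n')+[-1,1]^2)} .
\end{equation}
The vector $\ph\delta_0$ corresponds to the function $(h\nu)^{1/2}\ph$. So the left side of (\ref{eq:goal}) is $I(w_h,r)$, where
\[ w_h(\xi,\xi')=m_{T_c}(h\xi,-h\xi')\,(\nu^{1/2}\ph)(h\xi)\,(\nu^{1/2}\ph)(h\xi'),\qquad w_0:=w_h(0,0)=2\gamma_1/\pi . \]
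Fix a real even $\kappa\in C_c^\infty(\bR)$, equal to $1$ near $0$. For $1\le\Lambda\le h^{-1/2}$, set $\kappa_\Lambda=\kappa(\xi/\Lambda)$ and $w^\Lambda=w_0\,\kappa_\Lambda\otimes\kappa_\Lambda$. With $c=(1+i(\xi+\xi'))^{-1}$, the last equation in (\ref{eq:Htilde}) implies
\[ I(w,r)=I(cw,\dot q)+I(cw,B),\qquad B=r-i[q,r]-h\partial_tr . \]
Since $[\xi,A]=\sum_k\{p_k,[p_k/h,A]\}$, Lemma \ref{lm:r} shows that (\ref{eq:I}) applies to $B$. Near $(n,n')$, the $C^2$ norm of $c$ is $O(\jb{n-n'}/\jb n)$, and that of $w_h-w^\Lambda$ is $O((\jb n\jb{n-n'}/\Lambda)^{1/2})$. Hence $I(c(w_h-w^\Lambda),B)=O(\Lambda^{-1/2})$.

The terms with $\dot q$ are explicit. If $u(X+y)=\int e^{iP\cdot y}\check u(P)dP$, then
\[ I(cw,\dot q)=\int dP\,\check u(P)\int\frac{dk}{(2\pi)^3}\,\frac{w(\eps_+/h,\eps_-/h)\,\ph_+\ph_-}{(\nu_+\nu_-)^{1/2}\,(h+i\eps_++i\eps_-)}, \]
where $\pm$ now refers to $k\pm hP/2$, and $\eps_++\eps_-=2\eps(k)+h^2P^2/2$. We expand in $hP$, and for $w^\Lambda$ also in $P/\Lambda$ and $h\xi$. This gives
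\begin{align*}
I(cw_h,\dot q)&=u(X)\int\frac{\nu\ph^4m}{h+2i\eps}\,d\eps+O(h^{1/2})=(\gamma_1-i\gamma_2)u(X)+O(h^{1/2}),\\
I(cw^\Lambda,\dot q)&=u(X)\int\frac{w_0\kappa_\Lambda^2}{1+2i\xi}\,d\xi+O(\Lambda^{-1/2})=\gamma_1u(X)+O(\Lambda^{-1/2}).
\end{align*}
Therefore
\begin{equation}\label{eq:high} I(w_h,r)=I(w^\Lambda,r)-i\gamma_2u(X)+O(\Lambda^{-1/2}). \end{equation}

{\it Step 3: the Andreev approximation.} With $f_k(\tau')=U(\tau-\tau',\tau)\kappa_\Lambda e_k$, we have
\[ I(w^\Lambda,r)=w_0\int_0^\infty\langle f_1(\tau'),\dot q(\tau-\tau')f_2(\tau')\rangle\,d\tau' . \]
Let $L^0=\sigma\xi+q^0$, where $q^0$ is multiplication by $\psi^\sharp(t,X+v_Fs\omega)$. We compare $I(w^\Lambda,r)$ with
\[ A_\Lambda(X)=w_0\int_0^\infty\langle f_1^0(\tau'),u^\sharp(X+v_Fs\omega)f_2^0(\tau')\rangle\,d\tau',\qquad f_k^0(\tau')=e^{i\tau'L^0}\kappa_\Lambda e_k . \]
For $\tau'\ge\Lambda$ we use the second bound of Lemma \ref{lm:kato}, with $s$ measured from the original origin. There $\|\jb s f_k(0)\|\lesssim\jb X\Lambda^{1/2}$, and likewise for $f_k^0$. So both tails are $O(\jb X^2/\Lambda)$.

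For $\tau'\le\Lambda$ we use the norm $\|f\|_{(1)}=\|\jb sf\|+\|\jb s\xi f\|+\|\nabla_\omega f\|$. Since $2k-v_F=O(h\xi)$, (\ref{eq:xs}) gives $\|(hx\ph-\ph v_Fs\omega)f\|\lesssim h\|f\|_{(1)}$. By Duhamel's formula,
\[ \|(e^{iP\cdot hx}\ph-\ph e^{iv_FsP\cdot\omega})f\|\lesssim h\jb P^2\|f\|_{(1)} . \]
We integrate against the Fourier transform of $\psi$ and use $\ph^2-1=O(h\xi)$. The result is
\[ \|(q(\tau-\tau')-q^0)f\|\lesssim h\|f\|_{(1)}+h\tau'\|f\| , \]
and the same holds for $\dot q-u^\sharp$. Commuting $L^0$ with $s$, $\xi$, $s\xi$ and $\nabla_\omega$ shows that $\|f_k^0(\tau')\|_{(1)}\lesssim\jb{\tau'}^2\Lambda^{3/2}$. Thus $\|f_k-f_k^0\|\lesssim h\jb{\tau'}^3\Lambda^{3/2}$, and the integrals over $[0,\Lambda]$ differ by $O(h\Lambda^6)$. With (\ref{eq:high}),
\begin{equation}\label{eq:AL}
I(w_h,r)=A_\Lambda(X)-i\gamma_2u(X)+O\big(\jb X^2\Lambda^{-1/2}+h\Lambda^6\big).
\end{equation}
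We compare two values of $\Lambda$ and let $h\to0$ with $\psi$ fixed. This shows that $A_\Lambda=A_\infty+O(\jb X^2\Lambda^{-1/2})$ for some continuous $A_\infty$. If we prove $A_\infty=\gamma_1K_\psi u$, then (\ref{eq:AL}) with $\Lambda=h^{-1/7}$ gives (\ref{eq:goal}).

{\it Step 4: the limit.} The substitution $(\omega,s)\to(-\omega,-s)$ turns $L^0$ into $-\sigma L^0\sigma$. Hence the integrand of $A_\Lambda$ is even in $\tau'$. In the $s$-representation, $\kappa_\Lambda=\sqrt{2\pi}\,k_\Lambda$ with an even approximate identity $k_\Lambda$. Put $\Psi_\Lambda=k_\Lambda*\Psi$, with $\Psi$ as in the proof of Proposition \ref{prop:GL}. The eigenfunction expansion and Plancherel's theorem in $\tau'$ give
\[ A_\Lambda(X)=\frac{w_0}2\int d\omega\int dE\;\big[\Psi_\Lambda Q_u(E)\Psi_\Lambda^*\big]_{12}, \]
where $\Psi_\Lambda$ is evaluated at the point $X$ of the line with direction $\omega$. For $u'\in C_c^\infty(\bR^3)$ we obtain
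\[ 2\re\int\overline{u'}A_\Lambda\,dX=\frac{w_0v_F}2\int d\omega\,dy\,dE\;\tr\,Q^\Lambda_{u'}Q_u,\qquad Q_{u'}^\Lambda=\int\Psi_\Lambda^*(u')^\sharp\Psi_\Lambda\,ds . \]
Since $\partial_s\Psi_\Lambda=i\sigma E\Psi_\Lambda+O(1)$, the bound in (\ref{eq:Q}) holds for $Q^\Lambda_{u'}$, uniformly in $\Lambda$. By dominated convergence, (\ref{eq:Q}) and (\ref{eq:K}), the right side tends to $\pi w_0\re\int\overline{u'}K_\psi u$. As $\pi w_0=2\gamma_1$, the lemma follows.
\end{proof}

\section{Control of the linearized dynamics}\label{sec:lin}

We now prove Proposition \ref{prop:stab}. The norms $\|\cdot\|_{L^1}$ and $\|\cdot\|_{L^2}$ refer to the time $\tau$, with values in $L^2(\bR^3)$ or in the Hilbert-Schmidt class. We write $\ell Z=[Z,f_{T_c}(H_0)]$. On the $12$-entry, $\ell$ multiplies the momentum kernel by $1-f_{T_c}(\eps_+)-f_{T_c}(\eps_-)$.

\begin{lemma}\label{lm:ret}
Let $Z=Z^*$, $G$ and $E$ act on the shell, with $\partial_\tau Z+i[\sigma\xi,Z]=G+G^*+E$ on an interval starting at $\tau_0$. Then
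\[ \sup\|Z\|_2+h^{-1/2}\|\varrho[\ell Z]\|_{L^2}\lesssim\|Z(\tau_0)\|_2+\|\jb{hx}G\|_{L^2}+\|E\|_{L^1}=:B . \]
\end{lemma}

\begin{proof}
By (\ref{eq:xs}), $\|\jb sG\|_2\lesssim\|\jb{hx}G\|_2$ and $\|\jb{hx}^{-1}Z\|_2\lesssim\|\jb s^{-1}Z\|_2$. Lemma \ref{lm:free} therefore gives $\sup\|Z\|_2+\|\jb{hx}^{-1}Z\|_{L^2}\lesssim B$.

The kernel $z(x,x')$ of $Z_{12}$ evolves with the generator $h^{-1}(-\nabla_x^2-\nabla_{x'}^2-2\mu)$. In the relative coordinate $y=x-x'$, the Morawetz operator $A=i[-\nabla_y^2,\jb y]$ satisfies $i[-\nabla_y^2,A]\ge-\nabla^4\jb y=15\jb y^{-7}$. Since $z$ has bounded momenta, $\|Az\|_2\lesssim\|z\|_2$, and the same holds with the weights $\jb{hx}^{-1}$ or $\jb{hx'}^{-1}$. Integrating the derivative of $\langle z,Az\rangle$, we get $h^{-1}\|\jb y^{-7/2}z\|_{L^2}^2\lesssim B^2$. For each total momentum, $\varrho[\ell Z]$ is the pairing of $z$ with a Schwartz function of $y$, with uniform bounds. So $\|\varrho[\ell Z]\|_2\lesssim\|\jb y^{-7/2}z\|_2$.
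\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Only the compression of $\Xi$ to the shell contributes to $u$, and the other blocks evolve unitarily. So we assume that $\Xi$ acts on the shell.

{\it Step 1: the energy.} Let $\fm=\fm_{\wt H}$, as in (\ref{eq:m}). On Hilbert-Schmidt operators we have $c\le\fm\le C$ and $\fm[\wt H,A]=[\wt H,\fm A]=[A,\Gamma^\psi]$. By (\ref{eq:Htilde}), $\fm$ commutes with $\partial_\tau+i[L,\cdot]$. In terms of $Y=\fm^{-1}\Xi+\wh u$, equation (\ref{eq:lin}) becomes
\begin{equation}\label{eq:Y} \partial_\tau Y+i[L,Y]=\partial_\tau\wh u+ih[r,\wh u] . \end{equation}
We set
\[ \cN=\|Y\|_2+\|\nabla u\|_2+h\|u\|_2,\qquad \cM=\langle Y,\fm Y\rangle+\frac2g\|u\|_2^2-\langle\wh u,\fm\wh u\rangle . \]
Since $u$ has bounded momenta, $h\|\Xi\|_2\lesssim\cN\lesssim\|\Xi\|_2$. It suffices to show that
\[ \cN_*:=\sup_I\cN\lesssim\cN(\tau_0) \]
on every interval $I=[\tau_0,\tau_1]$ of length at most $\eta/h$, for some $\eta>0$ independent of $h$.

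We insert $\wt H=H_0+hq+O(h^2)$ and $\partial_\tau\wt H=h^2\dot q+O(h^3)$ in (\ref{eq:m}). A product of three off-diagonal operators and resolvents of $H_0$ has trace zero. Hence
\[ \langle\wh u,\fm\wh u\rangle=\langle\wh u,\fm_0\wh u\rangle+O(h^2\|u\|_2^2),\qquad \langle\wh u,(\partial_\tau\fm)\wh u\rangle=O(h^3\|u\|_2^2). \]
By (\ref{eq:static}), it follows that
\begin{equation}\label{eq:coer} c\,\cN^2-Ch^2\|u\|_2^2\le\cM\le C\cN^2 . \end{equation}
The terms of $\partial_\tau\cM$ containing $\partial_\tau u$ add up to $2\langle\partial_\tau\wh u,\Xi\rangle+\frac4g\re\int\overline{\partial_\tau u}\,u=0$. Thus
\begin{equation}\label{eq:dM} \partial_\tau\cM=2\langle Y,\fm\,ih[r,\wh u]\rangle+O(h\cN^2). \end{equation}
By Lemma \ref{lm:r}, $\|\eps r\|\lesssim h$. Together with $\|[\eps,\wh u]\|_2\lesssim\|\nabla u\|_2$, this gives $\|\wt H\wh ur\|_2+\|\wh ur\wt H\|_2\lesssim\cN$. Since $m_T$ is Lipschitz, we may replace $\fm$ in (\ref{eq:dM}) by the constant $m_T(0,0)$. A direct estimate of the remaining term gives only $h^{1/2}\cN^2$. The missing factor $h^{1/2}$ will come from local decay of $Y$.

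{\it Step 2: the source terms.} By Lemmas \ref{lm:angle} and \ref{lm:r},
\begin{equation}\label{eq:ur}
\|\jb{hx}\,h\wh ur\|_2+\|W^{-1}hF\wh uF^{-1}r\|_2\lesssim h^{3/2}\|u\|_2\le h^{1/2}\cN,\qquad \|[p,h\wh ur]\|_2\lesssim h^{3/2}\cN .
\end{equation}
With $u_k=(x\times\nabla)_ku$, we have $\wh u-F\wh uF^{-1}=-ihF\sum_k\{h\Omega_k,\wh u_k\}$. Since $h\|\jb{hx}^{-1}u_k\|_2\le\|\nabla u\|_2$, the same lemmas give
\begin{equation}\label{eq:ur2} \|h\wh ur-hF\wh uF^{-1}r\|_2\lesssim h^{3/2}\cN . \end{equation}

Let $0<\delta\le1$, $h\le\delta^2$ and $\eta\le\delta^2$. Until $\delta$ is fixed in Step 4, all constants are independent of it. Let $\cP$ be the cutoff $\kappa(|P|/(\delta h^{1/2}))$, where $P=-i\nabla$ on functions and $P=\ad p$ on operators. It is an average of translations over distances of order $(\delta h^{1/2})^{-1}$. It commutes with $\varrho$, with $\ell$, with $u\mapsto\wh u$ and with the free evolution. By (\ref{eq:ur}),
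\begin{equation}\label{eq:ur3} \|(1-\cP)(h\wh ur)\|_2\lesssim\delta^{-1}h\cN . \end{equation}
The translate $q_y$ of $q$ satisfies $\|W^{-1}(q_y-q)\|+\|\jb{hx}(q_y-q)\|\lesssim h|y|\jb{hy}^3$. So the operator $\cP(qY)-q\cP Y$, multiplied on the left by $W^{-1}$ or by $\jb{hx}$, has Hilbert-Schmidt norm $O(\delta^{-1}h^{1/2}\cN)$. With $v=\partial_\tau\cP u$, we conclude from (\ref{eq:Y}) that
\begin{equation}\label{eq:PY}
\partial_\tau\cP Y+i[L,\cP Y]=\wh v+G+G^*+E,\qquad \|\jb{hx}G\|_{L^2(I)}+\|E\|_{L^1(I)}\lesssim\cN_* .
\end{equation}
By (\ref{eq:ur}) and (\ref{eq:ur2}), there is a second decomposition of this form with $W^{-1}$ in place of $\jb{hx}$. We use the second one in Lemma \ref{lm:mor}. By (\ref{eq:angle}), $\|F[s,\wh v]\|_2\lesssim\delta h^{1/2}\|v\|_2$. Therefore
\begin{equation}\label{eq:decay} \|W\cP Y\|_{L^2(I)}\lesssim\cN_*+\delta h^{1/2}\|v\|_{L^2(I)} . \end{equation}

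{\it Step 3: the velocity.} We claim that, conversely,
\begin{equation}\label{eq:vel} h^{1/2}\|v\|_{L^2(I)}\lesssim B:=\cN_*+\|W\cP Y\|_{L^2(I)} . \end{equation}
The right side of (\ref{eq:lin}) equals $[Y,\Gamma^\psi]+h^2[r,\Xi]=\ell Y+O(h\cN)$. Hence, on $I$,
\begin{equation}\label{eq:v} v=\frac{ig}h\,\varrho[\ell\,\cP Y]+O(\cN)\qquad\text{in }L^2(\bR^3). \end{equation}
Extend $v$ by zero outside $I$. Let $Z$ solve $\partial_\tau Z+i[\sigma\xi,Z]=\wh v$ on $\bR$, with $Z=0$ for $\tau\le\tau_0$. We apply Lemma \ref{lm:ret} to $\cP Y-Z$, using (\ref{eq:PY}) and $\|\jb{hx}qW^{-1}\|\lesssim1$. This gives
\[ \|Z(\tau_1)\|_2+h^{-1/2}\|\varrho[\ell(\cP Y-Z)]\|_{L^2(I)}\lesssim B . \]
We apply the lemma again, to $Z$ on $[\tau_1,\infty)$. With (\ref{eq:v}), we arrive at
\begin{equation}\label{eq:two}
\|Z(\tau_1)\|_2+h^{1/2}\Big\|v-\frac{ig}h\varrho[\ell Z]\Big\|_{L^2(\bR)}\lesssim B .
\end{equation}

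Let $\wt v(z,P)=\int e^{iz\tau/h-iP\cdot x}\,v\,d\tau dx$ for $z\in\bR$, so that $\|\wt v\|_2^2=(2\pi)^4h\|v\|_{L^2}^2$. Up to constant factors, the two terms in (\ref{eq:two}) are $\|n^{1/2}\wt v\|_2$ and $\|(1-g\chi)\wt v\|_2$, where
\begin{align*}
n(z,P)&=\int\frac{dk}{(2\pi)^3}\,\ph_+^2\ph_-^2\,\delta(\eps_++\eps_--z),\\
\chi(z,P)&=\int\frac{dk}{(2\pi)^3}\,\ph_+^2\ph_-^2\,\frac{1-f_{T_c}(\eps_+)-f_{T_c}(\eps_-)}{\eps_++\eps_--z-i0}.
\end{align*}
For small $P$, the integrands are supported away from the critical point $k=0$ of $\eps_++\eps_-$. So $n$ and $\chi$ are continuous there, and $\chi\to0$ uniformly as $|z|\to\infty$. If $z/2\in(e_-,e_+)$, then $n(z,0)>0$. Otherwise $2\eps/(2\eps-z)<1$ for all $\eps\in(e_-,e_+)$, and so
\[ g\chi(z,0)=g\int\nu\ph^4m\,\frac{2\eps}{2\eps-z}\,d\eps<g\int\nu\ph^4m\,d\eps=1 . \]
Hence $n+|1-g\chi|\ge c>0$ for all real $z$ and small $P$. As $|P|\lesssim h^{1/2}$ on the support of $\wt v$, this proves (\ref{eq:vel}).

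{\it Step 4: conclusion.} We fix $\delta$ so small that (\ref{eq:decay}) and (\ref{eq:vel}) yield
\[ \|W\cP Y\|_{L^2(I)}+h^{1/2}\|v\|_{L^2(I)}\lesssim\cN_* . \]
By (\ref{eq:dM})--(\ref{eq:ur3}), we have $|\partial_\tau\cM|\lesssim h^{1/2}\cN\|W\cP Y\|_2+h\cN^2$. So $\cM$ varies on $I$ by $O(\eta^{1/2}\cN_*^2)$. Moreover,
\[ h\|u(\tau)-u(\tau_0)\|_2\le h|I|^{1/2}\|v\|_{L^2(I)}+2h\sup_I\|(1-\cP)u\|_2\lesssim(\eta^{1/2}+h^{1/2})\cN_* . \]
Now (\ref{eq:coer}) gives $\cN_*^2\lesssim\cN(\tau_0)^2+(\eta^{1/2}+h)\cN_*^2$. For small $\eta$ and $h$, the last term can be absorbed.
\end{proof}

\appendix

\section{Local Decay Estimates}\label{sec:app}

Let $\mathfrak k$ be a Hilbert space. On $L^2(\bR;\mathfrak k)\otimes{\mathbb C}^2$, with variable $s$ and $\xi=-i\partial_s$, we consider $L=\sigma\xi+q(\tau)$ for $\tau$ in an interval $I$. Here $q(\tau)$ is self-adjoint, continuous in $\tau$, and anticommutes with $\sigma$. Let $0<F\le1$ be an operator on $\mathfrak k$, and $W=\jb s^{-1}F$. We assume, for some $h\in[0,1]$, that
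\[ \|F^{-1}\jb s^2q\jb s^2F^{-1}\|\le C_0,\qquad \|[s,q]\|+\|[F,q]\|\le C_0h,\qquad h|I|\le C_0 . \]
All constants below depend only on $C_0$. Since $\|[e^{i\eta s},q]\|\le C_0h|\eta|$, we have for bounded $b$
\begin{equation}\label{eq:bq} \|[b(s),q]\|\lesssim h\|b'\|_{H^1}. \end{equation}

\begin{lemma}\label{lm:kato}
Let $\partial_\tau f+iLf=G$ and $\tau_0\in I$. Then
\[ \sup\|f\|+\|\jb s^{-1}f\|_{L^2}\lesssim\|f(\tau_0)\|+\|\jb sG\|_{L^2}. \]
If $G=0$, then also $\|(\tau-\tau_0)\jb s^{-2}f\|_{L^2}\lesssim\|\jb sf(\tau_0)\|$.
\end{lemma}

\begin{proof}
Let $a=e^{\lambda\arctan s}$. By (\ref{eq:bq}),
\[ i[L,\sigma a]=a^{1/2}\big(\lambda\jb s^{-2}-2i\sigma q\big)a^{1/2}+O(h)\ge c\jb s^{-2}-Ch \]
for a fixed large $\lambda$. We integrate the derivatives of $\langle f,\sigma af\rangle$ and of $\|f\|^2$, and bound the source terms by $\|\jb s^{-1}f\|\,\|\jb sG\|$. This gives the first estimate. If $G=0$, then $(\sigma s-\tau+\tau_0)f$ solves the equation with source $i[q,\sigma s]f$. The first estimate, applied to $f$ and to this function, gives the second.
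\end{proof}

\begin{lemma}\label{lm:free}
If $Z=Z^*$ solves $\partial_\tau Z+i[\sigma\xi,Z]=G+G^*+E$, on any interval, then
\[ \sup\|Z\|_2+\|\jb s^{-1}Z\|_{L^2}\lesssim\|Z(\tau_0)\|_2+\|\jb sG\|_{L^2}+\|E\|_{L^1}. \]
\end{lemma}

\begin{proof}
Integrate the derivatives of $\|Z\|_2^2$ and of $\langle Z,\sigma\arctan(s)Z\rangle$. For the term $G^*$, use that $\|Z\jb s^{-1}\|_2=\|\jb s^{-1}Z\|_2$.
\end{proof}

In the next estimate, the off-diagonal source $J$ enters only through its commutator with $s$.

\begin{lemma}\label{lm:mor}
Let $Y=Y^*$ solve $\partial_\tau Y+i[L,Y]=J+G+G^*+E$, where $J$ is Hilbert-Schmidt and anticommutes with $\sigma$. Then
\[ \|WY\|_{L^2}\lesssim B:=\sup\|Y\|_2+\|F[s,J]\|_{L^2}+\|W^{-1}G\|_{L^2}+\|E\|_{L^1}. \]
\end{lemma}

\begin{proof}
Functions of $(s,s')$ act on kernels by multiplication. The subscripts ${\rm d}$ and ${\rm o}$ denote the diagonal and off-diagonal parts with respect to $\sigma$. For $\lambda\ge1$ we set
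\[ \theta=\arctan(s-s'),\qquad A=\arctan s,\qquad \beta=e^{\lambda\theta A}\sinh(2\lambda\theta),\qquad b=(\beta/\theta)^{1/2}. \]
Here $b$ is a smooth positive function of $(\theta,A)\in[-\pi/2,\pi/2]^2$. We have $\partial_A\beta=\lambda\theta^2b^2$ and
\[ \partial_\theta\beta\ge(2-\pi/2)\,\lambda e^{\lambda\theta A}\cosh(2\lambda\theta)\ge b^2/5 . \]
Since $\theta^2+\jb{s-s'}^{-2}\ge1$, the functions $d_\pm=(\partial_s\pm\partial_{s'})\beta$ satisfy
\begin{equation}\label{eq:d}
d_+=\lambda\jb s^{-2}\theta^2b^2,\qquad d_-=d_++2\jb{s-s'}^{-2}\partial_\theta\beta\ge c\,b^2\big(\jb s^{-2}+\jb{s-s'}^{-2}\big),
\end{equation}
with $c$ independent of $\lambda$.

Let $Z=FY$. We differentiate $\langle Z,\sigma\beta Z\rangle$, with $\sigma$ acting from the left. The free part of $L$ contributes
\[ {\mathcal D}=\|d_+^{1/2}Z_{\rm d}\|_2^2+\|d_-^{1/2}Z_{\rm o}\|_2^2 . \]
By (\ref{eq:bq}), applied with one variable fixed, left and right multiplication by $q$ commute with smooth functions of $(\theta,A)$ up to $O(h)$. Right multiplication by $q$ therefore contributes only $O(h\|Y\|_2^2)$, and so does $[F,q]$. Left multiplication contributes $-i\langle Z,\sigma(q\beta+\beta q)Z\rangle$, which couples $Z_{\rm d}$ only with $Z_{\rm o}$. Up to $O(h\|Y\|_2^2)$, this is bounded by
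\[ 4\big|\langle\theta bZ_{\rm d},\sigma q\,(bZ_{\rm o})\rangle\big|\le4C_0\|\jb s^{-1}\theta bZ_{\rm d}\|_2\,\|\jb s^{-1}bZ_{\rm o}\|_2\le C\lambda^{-1/2}{\mathcal D}, \]
by (\ref{eq:d}). We fix $\lambda$ so large that the right side is at most ${\mathcal D}/2$.

Since $|\beta|\lesssim|s-s'|/\jb{s-s'}$, the term with $J$ is $O({\mathcal D}^{1/2}\|F[s,J]\|_2)$. Multiplication by $W$, on either side, commutes with $\beta$, and $\|YW\|_2=\|WY\|_2$. So the terms with $G$ and $G^*$ are $O(\|WY\|_2\|W^{-1}G\|_2)$. Integration over $I$ gives
\[ \|WY_{\rm o}\|_{L^2}^2\lesssim\int_I{\mathcal D}\,d\tau\lesssim B^2+B\|WY\|_{L^2}. \]
Finally, $Y_{\rm d}$ solves the free equation with source $-i[q,Y_{\rm o}]+(G+G^*+E)_{\rm d}$, which does not contain $J$. By Lemma \ref{lm:free}, $\|WY_{\rm d}\|_{L^2}\lesssim B+\|WY_{\rm o}\|_{L^2}$. The two bounds imply the claim.
\end{proof}

\end{document}
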